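\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf e}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Simply connected translating solitons]{Simply connected translating solitons\\ of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mean curvature flow, translators, entropy, pitchforks, Morse--Rad\'o theory.}
\subjclass[2020]{53E10, 53A10.}

\begin{document}

\begin{abstract}
We classify the complete, embedded, simply connected translating solitons in $\R^3$ of entropy less than $4$, with no assumption on width or symmetry. Those of entropy $3$ form a two-parameter family $P_{a,b}$, where $a,b\ge\pi$. For $a=b$ these are the pitchforks of Hoffman, Mart\'in and White. For $a\ne b$ they are new and contain no vertical line.

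Two further results hold for arbitrary finite entropy. Every such soliton other than the bowl lies in a slab. Moreover, for each $m\ge2$, those with $m+1$ asymptotic planes more than $\pi$ apart form a $(2m-2)$-parameter family of horizontal graphs, which we construct.
\end{abstract}

\maketitle

\section{Introduction}

A surface $\Sigma\subset\R^3$ is a \emph{translating soliton}, or \emph{translator}, if $\Sigma+t\ee_3$ is a mean curvature flow, that is, if $\vec H=\ee_3^\perp$. Its \emph{entropy} is
\[
\lambda(\Sigma)=\sup_{q\in\R^3,\ s>0}F_{q,s}[\Sigma],\qquad
F_{q,s}[\Sigma]=\frac1{4\pi s}\int_\Sigma e^{-|X-q|^2/4s}.
\]

\begin{Definition}
We denote by $\CC$ the class of complete, connected, embedded, simply connected translators of finite entropy. Two translators are \emph{congruent} if they differ by an isometry whose linear part fixes $\ee_3$.
\end{Definition}

The class $\CC$ contains the vertical planes and the complete graphs over domains of the $(x,y)$-plane. By \cite{HIMW19}, these \emph{vertical graphs} are the bowl, the $\Delta$-wings (strictly convex graphs over strips) and the grim reapers. For an interval $J=(a,a+w)$ with $w\ge\pi$, put
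\[
\kappa=\frac w\pi,\qquad \tau(w)=\sqrt{\kappa^2-1},\qquad
\gamma_J(x)=-\kappa^2\log\sin\frac{x-a}{\kappa}.
\]
The grim reapers over $J$ are the surfaces $z=\gamma_J(x)\pm\tau(w)y+\mathrm{const}$. The class also contains the pitchforks of Hoffman, Mart\'in and White \cite{HMW22}. These have entropy $3$, contain a vertical line, and exist for every width $2a\ge2\pi$.

Chini \cite{Chi20} showed that a member of $\CC$ which lies in a slab and has $\lambda<3$ is a plane or a vertical graph. Gama, Mart\'in and M\o ller \cite[Theorem 11.3]{GMM22} proved that a member of $\CC$ with $\lambda=3$ is a pitchfork, provided that it lies in a slab and contains a vertical line. Pitchforks of given width are unique by \cite{MSTW24}. The asymptotics of translators in slabs were refined in \cite{GMM25}, and Chini's theorem was extended to finite genus in \cite{GMM26}.

In this paper we remove both the slab and the line from the theorem of \cite{GMM22}. The slab is automatic, whatever the entropy. For convex translators such a dichotomy is due to Wang \cite{Wan11}.

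\begin{Theorem}\label{slab}
Let $\Sigma\in\CC$ not be a bowl. Then $\lambda(\Sigma)=m+1$ for an integer $m\ge0$. After a rotation about the $z$-axis there are numbers $a_0\le\dots\le a_m$ such that $\Sigma\subset\{a_0\le x\le a_m\}$ and such that, as $t\to+\infty$, $\Sigma-t\ee_3$ converges smoothly to the planes $\{x=a_j\}$, counted with multiplicity.
\end{Theorem}

We call $w_j=a_j-a_{j-1}$ the \emph{gaps} of $\Sigma$, and we write $J_j=(a_{j-1},a_j)$. The vertical line, in contrast, is not automatic. Our main result is the following classification.

\begin{Theorem}\label{main}
For all $a,b\ge\pi$ there is, up to congruence, exactly one $P_{a,b}\in\CC$ with entropy $3$ and gaps $a,b$. It is a graph $y=u(x,z)$ over the whole strip $(0,a+b)\times\R$. It contains a vertical line if and only if $a=b$, and then it is the pitchfork of width $2a$.

Every $\Sigma\in\CC$ with $\lambda(\Sigma)<4$ is congruent to a vertical plane, the bowl, a grim reaper, a $\Delta$-wing, or some $P_{a,b}$.
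\end{Theorem}

The surfaces $P_{a,b}$ begin an infinite sequence of families. When $w_j>\pi$, the function
\[
g_j(x,z)=(-1)^{j-1}\,\frac{z-\gamma_{J_j}(x)}{\tau(w_j)},\qquad x\in J_j,
\]
describes a grim reaper as a graph in the direction $\ee_2$.

\begin{Theorem}\label{trombone}
Let $m\ge2$, and let $a_0<\dots<a_m$ have all gaps larger than $\pi$. For each $(c_1,\dots,c_m)\in\R^m$ there is exactly one complete translating graph $y=u(x,z)$ over $(a_0,a_m)\times\R$ such that
\begin{equation}\label{shifts}
u-g_j\to c_j\quad\text{as $z\to+\infty$, locally uniformly in $J_j$},\qquad j=1,\dots,m.
\end{equation}
It has entropy $m+1$ and gaps $w_1,\dots,w_m$. Every $\Sigma\in\CC$ with these gaps is congruent to one of these graphs.
\end{Theorem}

Modulo translations there are $2m-2$ parameters. These surfaces are analogues of the ancient trombones of curve shortening flow, which were constructed by Angenent and You \cite{AY21} and characterized by Choi, Seo, Su and Zhao \cite{CSSZ26}.

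Complete graphs are simply connected (Theorem \ref{graphs} below), and so are complete stable translators \cite{KS19,IR19}. We therefore obtain the following. Part (i) was conjectured in \cite[Section 1]{GMM22}.

\begin{Corollary}
\begin{enumerate}[\upshape(i)]
\item A complete translating graph of finite entropy, in any direction, whose domain is not contained in a strip is a plane or a bowl.
\item The complete, connected, embedded, stable translators of entropy $3$ are the surfaces $P_{a,b}$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
We do not classify all of $\CC$: the case where $\lambda\ge4$ and some gap is at most $\pi$ remains open. The gaps of a graph are at least $\pi$ \cite[proof of Corollary 8.6]{GMM22}, so for graphs only the borderline value $\pi$ is left.
\end{Remark}

Section \ref{sec:slab} proves Theorem \ref{slab}. There, Morse--Rad\'o theory separates the sheets of a blow-down of high multiplicity, and linear theory then applies to each sheet. Sections \ref{sec:wings} and \ref{sec:graph} use the wings of \cite{GMM22} to show that the surfaces in question are horizontal graphs. Section \ref{sec:wide} proves Theorem \ref{trombone} by an explicit barrier and a flux argument of Jenkins--Serrin type \cite{JS66}. Section \ref{sec:pitchforks} proves Theorem \ref{main}. Its uniqueness part borrows from \cite{MSTW24} the idea of intersecting one solution with a sideways translate of another.

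\section{Preliminaries and Background}

Translators of finite entropy are proper and have bounded area ratios. We write $N=(N_1,N_2,N_3)$ for the unit normal and $A$ for the second fundamental form. With $\mathcal L=\Delta+\langle\nabla z,\nabla\,\cdot\,\rangle$ and $L=\mathcal L+|A|^2$, we have
\[
\Delta z=N_3^2,\qquad \mathcal Lx=\mathcal Ly=0,\qquad \mathcal Lz=1,\qquad LN_i=0.
\]
The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Horizontal graphs}
A graph $y=u(x,z)$ is a translator if and only if
\begin{equation}\label{eq}
\operatorname{div}\Big(\frac{e^zDu}{\sqrt{1+|Du|^2}}\Big)=0.
\end{equation}
We orient it so that $N_2>0$. For two solutions $u,\tilde u$, the vector field
\[
Y=e^z\Big(\frac{Du}{\sqrt{1+|Du|^2}}-\frac{D\tilde u}{\sqrt{1+|D\tilde u|^2}}\Big)
\]
satisfies
\begin{equation}\label{flux}
\operatorname{div}Y=0,\qquad |Y|\le e^z|N-\tilde N|,\qquad \langle Y,Du-D\tilde u\rangle\ge0,
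\end{equation}
and the last inequality is strict where $Du\ne D\tilde u$.

Graphs $x=v(y,z)$ satisfy the same equation. The first derivatives $\phi$ of $v$ solve
\begin{equation}\label{lin}
\mathcal P\phi:=\Big(\delta_{ik}-\frac{v_iv_k}{1+|Dv|^2}\Big)\phi_{ik}+\phi_z+\langle\mathbf b,D\phi\rangle=0,
\qquad |\mathbf b|\le C|Dv||D^2v|.
\end{equation}

\subsection{Rad\'o functions}
Let $F$ be a horizontal linear function, or $z-\phi(x,y)$, or $y-u(x,z)$, where the graphs of $\phi$ and $u$ are translators. Suppose that $F$ is nowhere locally constant on a translator $\Sigma$. Then $F|_\Sigma$ has no local extrema. Its critical points are isolated saddles, at which at least four arcs of the level set meet, and they persist under small perturbations of $F$ \cite{HMW23}. We shall use two consequences.
\begin{enumerate}
\item[(R1)] A compact piece of a translator lies over the convex hull of the vertical projection of its boundary. It has no interior maximum of $z$, and it lies above every bowl which lies below its boundary.
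\item[(R2)] Let $\Sigma\in\CC$, and let $F$ be a horizontal linear function or $z-\gamma_I(x)$. Then the level sets of $F|_\Sigma$ contain no Jordan curves. So the level set through a critical point contains four proper rays which meet only at that point. The same holds for the difference of two solutions of \eqref{eq} on a strip.
\end{enumerate}

\subsection{Translators in slabs}
We quote the following results, with the numbering of \cite{GMM22}.

\begin{Theorem}[\cite{GMM22}]\label{known}
Let $\Sigma\in\CC$ be non-planar, with $x$ bounded on $\Sigma$.
\begin{enumerate}[\upshape(a)]
\item {\upshape(4.3, 4.11, 7.4, 7.7)} For large $t_1$, the set $\Sigma\cap\{|y|\ge t_1\}$ has finitely many components, called \emph{wings}. A wing $W$ meets $\{|y|=t\}$ transversally in one proper curve for each $t\ge t_1$. It is of one of two types. A \emph{planar wing} is a graph $x=v(y,z)$ over a half-plane. On each curve of a \emph{reaper wing}, $z$ has a single local minimum, of value $f_W(t)$, and the minima cut $W$ into two graphs $x=v(y,z)$ over $\{z>f_W(|y|)\}$.
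\item {\upshape(7.2)} If $|y_i|\to\infty$, every component of a limit of $W-(0,y_i,z_i)$ is a plane or a complete vertical graph.
\item {\upshape(8.3, 9.2)} There is a reaper wing in $\{y>0\}$ and one in $\{y<0\}$.
\item {\upshape(5.3)} If $N$ omits $\pm\ee_2$, then $N_3$ has no zeros, so $\Sigma$ is a vertical graph.
\item {\upshape(10.1, due to Chini)} If $\lambda(\Sigma)<3$, then $\Sigma$ is a grim reaper or a $\Delta$-wing.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[{\cite[3.6, 3.7, 3.13, 4.1]{GMM22}}]\label{graphs}
A complete connected translating graph, in any direction, is simply connected. If it lies in a slab, then it has finite entropy, the limits of its vertical translates have multiplicity one, and either it is a plane or its direction is parallel to the slab.
\end{Theorem}

\section{Confinement to a slab}\label{sec:slab}

\begin{Lemma}\label{curv}
If $\Sigma\in\CC$ and $\lambda(\Sigma)\le\Lambda$, then $|A|\le C$ and $|A|\le C(|N_3|+|\nabla N_3|)$, where $C=C(\Lambda)$.
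\end{Lemma}

\begin{proof}
If the first bound failed, point-picking would produce a non-flat, properly embedded minimal surface of quadratic area growth. By (R1), a Jordan curve of diameter $\delta\le1$ in $\Sigma$ bounds a disk of diameter at most $C\delta$. So the minimal surface would be simply connected, and hence a plane \cite{SS83}.

Where $|N_3|\ge1/2$, the second bound follows from the first. Elsewhere $|\nabla z|^2\ge3/4$, and it follows from $|\operatorname{tr}A|=|N_3|$ and $|A(\nabla z,\cdot)|=|\nabla N_3|$.
\end{proof}

Fix $\Sigma\in\CC$ with $0\in\Sigma$, and set $\lambda=\lambda(\Sigma)$ and
\[
\Theta(p,r)=F_{p+r^2\ee_3,\,r^2}[\Sigma],\qquad M^{p,r}_t=r^{-1}(\Sigma-p+r^2t\,\ee_3).
\]
By Huisken's monotonicity formula \cite{Hui90}, $\Theta(p,r)$ increases to $\lambda$ as $r\to\infty$; see \cite[Section 2.3]{SW23}. If $\phi\ge0$ is a convex Lipschitz function of $(x,y)$, the same formula gives
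\begin{equation}\label{mean}
\phi(p)\le\frac1{4\pi s}\int_\Sigma\phi\,e^{-|X-p-s\ee_3|^2/4s}\qquad(p\in\Sigma,\ s>0).
\end{equation}

\begin{Proposition}\label{sheets}
Suppose that $\Sigma$ is not a bowl. Then $\lambda=n$ is an integer. If $r_i\to\infty$ and $\Theta(p_i,r_i)\to\lambda$, then a subsequence of the flows $M^{p_i,r_i}_t$, $t<-1$, converges locally smoothly, with $n$ sheets, to a static vertical plane through the origin.
\end{Proposition}

\begin{proof}
A subsequence converges to an integral Brakke flow, and the supports converge locally in the Hausdorff sense. For $t<-1$ the limit has Gaussian area $\lambda$, so it shrinks self-similarly. It is invariant under vertical translations \cite[8.8]{Ilm94}, \cite[Section 2.3]{SW23}. At time $-s<-1$ it is therefore $\sqrt s\,\Gamma\times\R$, where $\Gamma$ is an integral $1$-varifold in $\R^2$ which is stationary for the Gaussian metric. We write $r=r_i$ and centre the coordinates at $p_i$.

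\smallskip
\emph{Step 1: horizontal slices.} Let
\[
T=\{|x|,|y|\le Rr,\ s_1r^2\le z\le s_2r^2\},
\]
with $R$ and $1<s_1<s_2$ fixed. Then $\Sigma\cap T$ has area at most $Cr^3$. Test $\Delta z=N_3^2$ against $\varphi^2\chi$, where $\varphi(x,y)$ and $\chi(z)$ are cut-offs at scales $r$ and $r^2$. Since $|\langle\nabla\varphi,\nabla z\rangle|\le|D\varphi||N_3|$, we get $\int_{\Sigma\cap T}N_3^2\le Cr$. The Caccioppoli inequality for $LN_3=0$ and Lemma \ref{curv} improve this to
\begin{equation}\label{L2}
\int_{\Sigma\cap T}\big(N_3^2+|A|^2\big)\le Cr.
\end{equation}

Let $\Gamma^i_s\subset\R^2$ be the slice $\Sigma\cap\{z=sr^2\}$, scaled by $1/r$. For $\varphi\in C_c^\infty(\R^2)$, consider the functions
\[
s\longmapsto\int_{\Gamma^i_s}\varphi\,|\nabla z|.
\]
By the coarea formula and \eqref{L2} they converge weakly to $s\mapsto\int_{\sqrt s\Gamma}\varphi$. By the divergence theorem, $\Delta z=N_3^2$ and \eqref{L2}, their total variations are locally bounded. So a subsequence converges almost everywhere.

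Since $|\nabla N_3|\le C$, a unit ball about a point where $|N_3|\ge r^{-1/8}$ contributes at least $cr^{-1/2}$ to \eqref{L2}. Hence the values of $s$ whose slice contains such a point of $T$ have measure $O(r^{-1/2})$. On the other slices the curvature $k$ of $\Gamma^i_s$ satisfies $|k|\le2r|A|$ in $T$, and by \eqref{L2} the integral of $\int k^2$ over these values of $s$ is bounded.

By Fatou's lemma, every interval in $(1,\infty)$ now contains an $s$ with the following properties along a subsequence. The curves $\Gamma^i_s$ converge to $\sqrt s\,\Gamma$ as measures, $N_3\to0$ on them locally uniformly, and $\int k^2$ is locally bounded. We call such an $s$ \emph{good}. The convergence is then in $C^1$, so $\Gamma$ is a union of $C^1$ curves without transverse crossings. But $\Gamma$ is also a geodesic network \cite{AA76}. It therefore has no junctions. By \cite{AL86} it is a line through the origin or the circle of radius $\sqrt2$, with some multiplicity $n$.

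\smallskip
\emph{Step 2: the line.} Suppose that $\Gamma$ is $\{x=0\}$, so that $\lambda=n$. Take $s_1,s_2$ good. Then $\Sigma\cap T\subset\{|x|=o(r)\}$, and each horizontal face of $T$ meets $\Sigma$ in $n$ graphs over the $y$-interval.

For regular values $y_1<y_2$ of $y$, let $S=\Sigma\cap T\cap\{y_1\le y\le y_2\}$. A Jordan curve in the interior of $S$ bounds a disk in $\Sigma$. By (R1) this disk could leave $S$ only through the bottom face, and it would do so along closed curves. There are none, so the components of $S$ are disks. By (R2), each regular level of $y$ in $S$ consists of $n$ arcs. Morse theory shows that $y$ has $n-\chi(S)\le n-1$ critical points in $S$, counted with multiplicity.

We can thus choose $y_1<-Rr/2$ and $y_2>Rr/2$ at distance more than $\pi$ from all critical values and from $\pm Rr$. Suppose that an arc of $\{y=y_k\}$ had both ends on the bottom face. It would sweep out a band over $|y-y_k|<\pi/2$, on which $z+\log\cos(y-y_k)$ would have an interior maximum. This is impossible. Hence the $n$ arcs join the bottom face to the top face, and they do so in order because they are disjoint.

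It follows that $S$ has $n$ boundary curves. So $S$ consists of $n$ disks, each of which covers the rectangle $[y_1,y_2]\times[s_1r^2,s_2r^2]$ under projection. The flow of each disk has a limit of multiplicity at least one, hence exactly one. By the local regularity theorem \cite{Whi05} the convergence is smooth. Finally, let $s_1\to1$ and $s_2,R\to\infty$.

\smallskip
\emph{Step 3: the circle.} Fix a radial bump function supported in the unit ball, and let $\beta(p,r)$ be its integral over $M^{p,r}_{-2}$. Along sequences as in the statement, $\beta$ can accumulate only at $0$ (the circle) and at one positive number (the line). Now $\beta$ is continuous in $r$, the hypothesis survives increasing $r_i$, and $\beta(p,r)-\beta(0,r)\to0$ as $r\to\infty$ for fixed $p$. So if the circle occurs at all, it occurs with $p_i=0$. The limit is then the shrinking cylinder for all $t<0$.

Let $h=sr^2$ with $s$ good. The slice at height $h$ contains $n$ Jordan curves which wind around the $z$-axis. By (R1), each bounds an open disk $D\subset\Sigma$ which is a component of $\Sigma\cap\{z<h\}$. The disk $D$ meets the $z$-axis at some point $q$. Hausdorff convergence gives $z(q)\le h/4$, and comparison with a bowl gives $z(q)\ge-Cr^2$.

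Apply the monotonicity formula to each component of $\Sigma\cap\{z<h\}$ separately, cutting off near height $3h/4$. The Gaussians used have scale $O(r)$ and centres at height at most $h/2$, so the errors are $o(1)$. Write $F=F_{\frac h2\ee_3,\frac h2}$. Monotonicity based at $q$ shows that $D$ has area at least $cr^2$ in $B_{Cr}(\frac h2\ee_3)$, so $F[D]\ge c$. The components $D_0$ containing the origin exhaust $\Sigma$, so monotonicity based at the origin gives $F[D_0]\to\lambda$. Since $F[\Sigma]\le\lambda$, each disk $D$ equals $D_0$. Thus $n=1$.

A translator in $\R^3$ which has the shrinking cylinder, with multiplicity one, as a tangent flow at $-\infty$ is a bowl \cite{Her20}. This was excluded.
\end{proof}

For the rest of the section, $\Sigma$ is neither a bowl nor a plane. Note that for $p_i=0$ the convergence in Proposition \ref{sheets} holds for all $t<0$.

\begin{Lemma}\label{growth}
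After a rotation about the $z$-axis, $|x|\le C(1+|y|+|z|)^{1/20}$ on $\Sigma$.
\end{Lemma}

\begin{proof}
Let $Q_r=\{x^2+y^2\le r^2,\ |z|\le r^2\}$, and set
\[
e(r)=\frac1r\min_\nu\sup_{\Sigma\cap Q_r}|\langle X,\nu\rangle|,\qquad E(r)=\sup_{r'\ge r}e(r')>0,
\]
where $\nu$ runs over the horizontal unit vectors. Let $\nu(r)$ be a minimizer. Proposition \ref{sheets} and \eqref{mean}, with $s=4r^2-z(p)$, show that $E(r)\to0$. For large $r$ the set $\Sigma\cap Q_r$ contains a point with $x^2+y^2\ge r^2/4$. Hence, with suitable signs,
\begin{equation}\label{tilt}
|\nu(r')-\nu(r)|\le CE(r)\qquad\text{for } r\le r'\le2r.
\end{equation}

We claim that there is $C_0$ such that $\limsup_{r\to\infty}e(Kr)/E(r)\le C_0/K$ for every $K\ge1$. Take $r_i\to\infty$, write $E_i=E(r_i)$, and rotate so that $\nu(r_i)=\ee_1$. Summing \eqref{tilt} over dyadic scales gives
\begin{equation}\label{three-halves}
|x|\le CE_i\big(1+|X|+\sqrt{|t|}\big)^{3/2}\quad\text{on }M^{0,r_i}_t .
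\end{equation}
Write the $n$ sheets as $x=E_iV^i_j(y,z,t)$. A subsequence of $V_j^i$ converges smoothly to an ancient solution $V_j$ of the heat equation, which is affine and static by \eqref{three-halves}. It does not depend on $z$, because $\partial_tV^i_j=-r_i\partial_zV^i_j$. Since the sheets are ordered, $V_j=\alpha_j+\beta y$ with a common $\beta$, and $|\alpha_j|\le C$.

Apply \eqref{mean} to $\phi=|x-E_i\beta y|$, with $p\in\Sigma\cap Q_{Kr_i}$ and $s=4K^2r_i^2-z(p)$. The tails are controlled by \eqref{three-halves}, and we obtain
\[
\phi(p)\le E_ir_i\Big(\sum_j|\alpha_j|+o(1)\Big).
\]
This proves the claim.

Thus $E(Kr)\le2C_0E(r)/K$ for large $r$. As $K$ is arbitrary, $E(r)\le C_\delta r^{\delta-1}$ for every $\delta>0$. By \eqref{tilt}, $\nu(r)$ converges at the same rate, and we rotate its limit to $\ee_1$. Then $|x|\le C_\delta r^\delta$ on $\Sigma\cap Q_r$ for $r\ge1$, and the lemma follows.
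\end{proof}

\begin{proof}[Proof of Theorem \ref{slab}]
Put $m=n-1$. We first enlarge the region where $\Sigma$ is graphical. For large $r$ we have $|x|\le Cr^{1/4}$ on $\Sigma\cap\{|y|,|z|\le2r^5\}$. By Proposition \ref{sheets} and interior estimates, there is $\eps_0>0$ with the following property for all large $r$. If $p=(0,y_0,z_0)$ with $|y_0|,|z_0|\le r^5$ satisfies
\begin{equation}\label{dense}
\Theta(p,r)\ge n-\eps_0,
\end{equation}
then over $\{|y-y_0|\le2r,\ 2r^2\le z-z_0\le8r^2\}$ the surface consists of $n$ graphs $x=v(y,z)$ with $r|Dv|+r^2|D^2v|\le Cr^{1/4}$.

In that case let $p'=p+(0,y',z')$, where $|y'|\le r$ and $3r^2\le z'\le6r^2$. The $n$ graphs give
\[
\Theta(p',r)\ge\Theta(p',\sqrt r)\ge n-o(1),
\]
so $p'$ satisfies \eqref{dense} too. The origin satisfies \eqref{dense}. Given $(y,z)$ with $z$ large and $|y|\le z^{3/4}$, take $r=z^{1/5}$. Then $\lfloor r^3/4\rfloor$ such steps lead from the origin to $(0,y,z-4r^2)$. Hence, over $\mathcal V=\{z\ge z_1,\ |y|\le z^{3/4}\}$, the surface consists of graphs $v_0<\dots<v_m$ with
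\[
|Dv_j|\le Cz^{-3/20},\qquad |D^2v_j|\le Cz^{-7/20}.
\]

The function $B=z^{-2}(1+y^{24}z^{-16})$ is bounded below by a positive constant on $\partial\mathcal V$. It satisfies $B_z\le-2B/z$, $|DB|\le Cz^{-2/3}B$ and $|D^2B|\le Cz^{-4/3}B$. In \eqref{lin} we have $|\mathbf b|\le Cz^{-1/2}$, so $\mathcal PB<0$ if $z_1$ is large. Since $Dv_j\to0$ at infinity, the maximum principle gives $|Dv_j|\le CB$. Thus $|Dv_j|\le Cz^{-2}$ for $|y|\le z^{2/3}$, and in this region $v_j$ tends uniformly to a constant $a_j$.

Finally, apply \eqref{mean} to $(x-a_m)_+$ and $(a_0-x)_+$, and let $s\to\infty$. The integrals tend to $0$, so $a_0\le x\le a_m$ on $\Sigma$.
\end{proof}

\section{Asymptotic behaviour of the wings}\label{sec:wings}

Let $\Sigma$ be as in Theorem \ref{slab} and not a plane, so that $a_0<x<a_m$ on $\Sigma$. For a planar wing we set $f_W(t)=-t$. By Theorem \ref{known}(a), each graph $v_j$ continues into one wing on each side. So $v_j$ extends to a domain $\{z>\varphi_j(y)\}$, where for large $|y|$ we have $\varphi_j(y)=f_W(|y|)$ for the wing $W$ in question. We call this graph the \emph{sheet} $S_j$. Outside a compact set, the sheets and the curves of minima cover $\Sigma\cap\{z>-|y|\}$.

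Closely related asymptotics are proved in \cite{GMM25}. We include a proof of the form that we need.

\begin{Proposition}\label{asym}
\begin{enumerate}[\upshape(i)]
\item Where $z-\varphi_j(y)\ge C$, we have
\[
|v_j-a_j|+|Dv_j|+|D^2v_j|\le Ce^{-c(z-\varphi_j(y))}.
\]
\item If a reaper wing $W$ joins $S_j$ to $S_k$, $j<k$, then $w=a_k-a_j\ge\pi$ and $f_W'$ converges to $\tau(w)$ or $-\tau(w)$. The surfaces $W-(0,\pm t,f_W(t))$ converge as $t\to\infty$ to a grim reaper over $(a_j,a_k)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
On the curve of minima of a reaper wing we have $N_1=0$. So, by Theorem \ref{known}(b), limits along this curve are grim reapers or $\Delta$-wings. In particular $f_W$ is eventually smooth with bounded derivative, and we may take $\varphi_j$ Lipschitz.

A limit taken at points of $S_j$ with $z-\varphi_j(y)\to\infty$ is a plane. For bounded $y$ this is Theorem \ref{slab}. For $|y|\to\infty$, a non-planar limit would produce a local minimum of $z$ on the slice curve far above $f_W$, and there is none. Thus $|Dv_j|+|D^2v_j|\to0$ as $z-\varphi_j(y)\to\infty$.

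Let $\tilde\varphi$ be a mollification of $\varphi_j$ with $|\tilde\varphi''|\le1/4$, and put $d=z-\tilde\varphi(y)$. For $d\ge d_0$ we have $\mathcal Pd\ge1/2$, and so $\mathcal Pe^{-cd}\le-\frac c4e^{-cd}$ for small $c$. Let $\phi$ be a first derivative of $\pm v_j$, and choose $C$ so that $\phi\le Ce^{-cd}$ for $d_0\le d\le d_0+1$. If $\phi-Ce^{-cd}$ had a positive supremum on $\{d\ge d_0\}$, it would be approached at points with bounded $d$. Translating and passing to a limit, we would obtain an interior maximum of a strict subsolution. Hence $|Dv_j|\le Ce^{-cd}$. Integration in $z$ and elliptic estimates give (i).

By (i), every limit along the curve of minima of $W$ is a graph over $(a_j,a_k)\times\R$. Suppose that $f_W'$ had no limit. Then there would be $\sigma\ne\pm\tau(w)$ and $t_i\to\infty$ with $f_W'(t_i)=\sigma$ and $f_W''(t_i)\le0$. The corresponding limit could be neither a grim reaper nor a $\Delta$-wing. So $f_W'$ converges, and (ii) follows.
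\end{proof}

We call a reaper wing \emph{rising} if $\lim f'_W>0$, and \emph{falling} if $\lim f'_W<0$. By Proposition \ref{asym}, its slices $\{|y|=t\}$ become uniformly $C^1$-close to vertical translates of the curve $z=\gamma_J(x)$, where $J=(a_j,a_k)$. We shall count intersections of such slices with the following lemma.

\begin{Lemma}\label{cross}
Let $0<|\delta|\ne|J|$. Two proper embedded curves which are sufficiently $C^1$-close to vertical translates of the graphs of $\gamma_J$ and $\gamma_{J+\delta}$ meet at most once. If $|\delta|>|J|$, they are disjoint.
\end{Lemma}

\begin{proof}
The second claim is clear. The tangent angle of $\gamma_J$ is a continuous, strictly increasing function of $x\in\bar J$. So for $|\delta|<|J|$ all crossings are transverse and have the same sign. Each curve separates the plane, so consecutive crossings would have opposite signs.
\end{proof}

\section{Translators that are horizontal graphs}\label{sec:graph}

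In this section $\Sigma\in\CC$ has entropy $m+1\ge3$, and we assume that
\begin{equation}\label{hyp}
m=2\qquad\text{or}\qquad w_j>\pi\ \text{ for all }j.
\end{equation}

\begin{Lemma}\label{zigzag}
After reflecting $y\mapsto-y$ if necessary, the following holds for $j=1,\dots,m$. The sheets $S_{j-1}$ and $S_j$ are joined by a reaper wing $W_j\subset\{(-1)^{j-1}y>0\}$. Moreover $w_j\ge\pi$, and $W_j$ is rising if $w_j>\pi$. The two remaining halves of $S_0$ and $S_m$ lie on planar wings or on a falling wing.
\end{Lemma}

We call these remaining parts of $S_0$ and $S_m$ the \emph{outer halves}.

\begin{proof}
Two sheets cannot be joined on both sides. Otherwise, outside a large box, they and their two wings would form an end disjoint from the other sheets, whereas $\Sigma$ has only one end.

Next we show that if $w_j>\pi$, then some rising wing lies over an interval containing $J_j$. Let $I$ be an interval of length $\pi$ with $\bar I\subset J_j$. If there were no such wing, Proposition \ref{asym} would force $z\to-\infty$ along every divergent sequence in $\Sigma\cap\{x\in\bar I\}$. Then $z-\gamma_I(x)$ would attain a maximum on $\Sigma\cap\{x\in I\}$, which is impossible.

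Let $m=2$. By Theorem \ref{known}(c), each side has one reaper wing and one planar wing. These are disjoint, so the reaper wing joins adjacent sheets. The two observations above now give the lemma.

Let all gaps exceed $\pi$. Suppose that a rising wing $W$ joined two non-adjacent sheets. By embeddedness it would enclose a reaper wing $W'$ of smaller width with $f_{W'}>f_W$. But $\tau$ is strictly increasing, so $\lim f'_{W'}<\lim f'_W$, a contradiction. Hence $S_{j-1}$ and $S_j$ are joined by a rising wing $W_j$ for each $j$. The wings $W_j$ and $W_{j+1}$ share a sheet, so they lie on opposite sides. A reaper wing joining $S_0$ to $S_m$ is not rising, so it is falling.
\end{proof}

From now on we normalize $\Sigma$ as in Lemma \ref{zigzag}.

\begin{Proposition}\label{isgraph}
The surface $\Sigma$ is a graph $y=u(x,z)$ over the whole strip $(a_0,a_m)\times\R$. For each $j$, the function $f_{W_j}$ is eventually increasing and tends to $+\infty$.
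\end{Proposition}

\begin{proof}
\emph{Step 1: $N_2$ has no zeros.} Suppose that it has. By the strong maximum principle its zero set is not discrete, whereas the critical set of $x$ is discrete. So there is a point with $N_2=0$ and $N_3\ne0$. It is a critical point of $z-\gamma_I(x)$ for some interval $I$ of length $\pi$. Since critical points persist, we may assume that no $a_j$ is an endpoint of $I$. Let $G=\{z=\gamma_I(x)+h\}$ be the level set through the critical point.

By Theorem \ref{slab}, the set $\Sigma\cap G\cap\{|y|\le t\}$ is compact. By (R2), $\Sigma\cap G\cap\{|y|=t\}$ therefore has at least four points for large $t$. We count these points with Proposition \ref{asym}.
\begin{itemize}
\item If $W_j$ is rising, its slice meets $G$ only where $G$ is nearly vertical. It does so once for each endpoint of $I$ in $J_j$.
\item If $w_j=\pi$, the same upper bound follows from Lemma \ref{cross}.
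\item In $\{z\ge h\}$, the slices of the outer halves converge to the lines $x=a_0$ and $x=a_m$. They meet $G$ once for each of $a_0,a_m$ that lies in $I$.
\end{itemize}
The total is at most
\[
\#\big(\partial I\cap(a_0,a_m)\big)+\#\big(\{a_0,a_m\}\cap I\big)\le2,
\]
a contradiction.

Thus a line parallel to $\ee_2$ always crosses $\Sigma$ from the same side, and so at most once. Hence $\Sigma$ is a graph over a connected open set $\Omega\subset(a_0,a_m)\times\R$.

\smallskip
\emph{Step 2: the domain.} A boundary point of $\Omega$ inside the strip is a limit of projections of points of some $W_j$ with $|y|\to\infty$. So it suffices to prove that $f=f_{W_j}\to+\infty$. This is clear unless $m=2$ and $w_j=\pi$. Since $N_2\ne0$, the derivative $f'$ has no zeros. If $f\to-\infty$, the line $x=a_1$ consists of such limit points. It then misses $\Omega$, which contradicts connectedness.

Suppose that $f$ has a finite limit $h$. Then the curve $\ell=\{z=\gamma_{J_j}(x)+h\}$ lies in $\partial\Omega$, and $\Omega$ contains the part of $J_j\times\R$ below $\ell$. The normal $N$ extends continuously to $\ell$ as the normal of the grim reaper. The map $\zeta=e^{z+i(x-a_{j-1})}$ takes this region onto the convex strip $0<\operatorname{Im}\zeta<e^h$, and it takes $\ell$ to the upper edge.

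By \eqref{eq} there is a function $\Psi$ on this strip with $d\Psi=e^z(N_1\,dz-N_3\,dx)$. In the metric $|d\zeta|^2$ we have $|d\Psi|^2=1-N_2^2<1$. On the upper edge $\Psi=\operatorname{Re}\zeta$, up to sign and an additive constant. So $|\Psi(\zeta)-s|\le|\zeta-s-ie^h|$ for all real $s$. Letting $s\to\pm\infty$ gives $\Psi=\operatorname{Re}\zeta$ everywhere, which contradicts $|d\Psi|<1$.
\end{proof}

\begin{Remark}
In particular, the pitchfork of width $2\pi$ is a graph over the whole strip. This point was left open in \cite[Section 2]{GMM22}.
\end{Remark}

\section{Translators with gaps larger than $\pi$}\label{sec:wide}

Throughout this section $m\ge2$ and all $w_j>\pi$. For $x\in J_j$, let $\nu(x)$ be the unit normal of the graph of $g_j$. It extends to a Lipschitz map on $[a_0,a_m]$ with $\nu(a_j)=(-1)^{j-1}\ee_1$.

\begin{Lemma}\label{exp}
Let $u$ be as in Proposition \ref{isgraph}. Then \eqref{shifts} holds for some constants $c_j$, and $|N(x,z)-\nu(x)|\le Ce^{-cz}$ for $z\ge0$.
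\end{Lemma}

\begin{proof}
By symmetry we may consider $W=W_j\cap\{y\ge y_0\}$ with $j$ odd. Let $\mathbf r=(0,1,\tau)/\kappa$ be the direction of the rulings of the limiting grim reaper. Put $\rho=\langle X,\mathbf r\rangle$ and $\phi=\langle N,\mathbf r\rangle$. Then $L\phi=0$, and $\phi\to0$ at infinity in $W$.

Let $\chi=e^{-\eps\rho}(1+KN_2)$ with $0<\eps\le\tau/2\kappa$. Since $\mathcal L\rho=\tau/\kappa$,
\[
e^{\eps\rho}L\chi\le-\frac{\eps\tau}{2\kappa}(1+KN_2)+|A|^2-2\eps K\langle\nabla\rho,\nabla N_2\rangle .
\]
On the grim reaper $|A|^2\le N_2/\tau$ and $\langle\nabla\rho,\nabla N_2\rangle=0$. By Proposition \ref{asym} these relations hold on $W$ up to errors that tend to $0$ uniformly as $y_0\to\infty$. Choosing first $K$ and then $y_0$ large, we get $L\chi<0$ on $W$. If $\eps$ is small, Proposition \ref{asym}(i) also gives $|\phi|\le C\chi$ on $\partial W$.

Let $W^0=W\cap\{z\le f_W(y)+d_0\}$, where $d_0$ is so large that $|N_1|\ge1/2$ on $W\setminus W^0$. Note that $N_2\ge c$ on $W^0$. Let $\eta\ge0$ be the least number for which $\psi=C\chi+\eta N_2\pm\phi$ is nonnegative on $W^0$. On $W\setminus W^0$ the quotient $\psi/|N_1|$ satisfies the minimum principle, so $\psi\ge0$ on all of $W$. If $\eta>0$, then $\psi$ has an interior zero, which contradicts $L\psi<0$. So $\eta=0$, and elliptic estimates give $|\phi|+|\nabla\phi|\le Ce^{-\eps\rho}$ on $W\cap\{y\ge y_0+1\}$.

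The flow lines of $\nabla\rho/|\nabla\rho|^2$ have velocity $\mathbf r+O(|\phi|)$, and along them $N$ changes at the rate $O(|\nabla\phi|)$. Integrating, we find that $W-t\mathbf r$ converges to a grim reaper $y=g_j+c_j$, and that $|N-\nu(x)|\le Ce^{-\eps\rho}\le Ce^{-cz}$ on the far part of $W$. On the rest of $\Sigma\cap\{z\ge0\}$ the estimate follows from Proposition \ref{asym}(i).
\end{proof}

\begin{Proposition}[Comparison]\label{compare}
Let $u,\tilde u$ be as in Lemma \ref{exp}, with the same numbers $a_j$. If $c_j\le\tilde c_j$ for all $j$, then $u\le\tilde u$.
\end{Proposition}

\begin{proof}
By adding a small constant to $\tilde u$ we may assume that $c_j<\tilde c_j$. We first show that, for every $\eps\in(0,1)$ and large $Z$,
\begin{equation}\label{area}
\int_{a_0}^{a_m}(u-\tilde u)_+(x,Z)\,dx\le C_\eps Ze^{-(1-\eps)Z}.
\end{equation}
The integral is the area of the slice at height $Z$ of $E=\{\tilde u<y<u\}$. Given $\eta>0$, there is $Z_0$ such that $u<\tilde u$ on $\{z\ge Z_0\}$ outside the columns $\{|x-a_j|<\eta\}$. In such a column the two surfaces are parts of the sheets $x=v_j$ and $x=\tilde v_j$. By Proposition \ref{asym}, their first and second derivatives there are as small as we like if $\eta$ is small and $Z_0$ is large. Moreover $N_1$ has the same sign on both.

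So the part of $E$ in the column is the region between the sheets over a set on which $\phi=\pm(v_j-\tilde v_j)$ is positive. The function $\phi$ vanishes on the boundary of this set in $\{z>Z_0\}$. It also tends to $0$ at infinity in the set: for $z\to\infty$ because $\eta$ was arbitrary, and for bounded $z$ by Proposition \ref{asym}(i). It solves a linear equation with no zeroth order term whose coefficients are close to those of $\Delta+\partial_z$. Hence $e^{-(1-\eps)z}$ is a supersolution, and $\phi\le Ce^{-(1-\eps)z}$. The set lies in $\{|y|\le Cz\}$, except along the outer halves, where $\phi\le Ce^{-c|y|}$. Integration in $y$ gives \eqref{area}.

Let $\chi=\min\{(u-\tilde u)_+,1\}$, and let $Y$ be as in \eqref{flux}. Integrate $\operatorname{div}(\chi Y)$ over rectangles which exhaust $(a_0,a_m)\times(-\infty,Z)$. The lateral terms vanish in the limit, since $N-\tilde N\to0$ at the edges of the strip. The bottom term vanishes because of the factor $e^z$. By Lemma \ref{exp} and \eqref{area},
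\[
\int_{\{z<Z\}}\langle D\chi,Y\rangle\le C_\eps Ze^{(\eps-c)Z}.
\]
Take $\eps<c$ and let $Z\to\infty$. Then $Du=D\tilde u$ on $\{0<u-\tilde u<1\}$, so $\chi$ is constant. Since $\chi$ vanishes somewhere, $u\le\tilde u$.
\end{proof}

For existence we need a supersolution which is asymptotic to a grim reaper but defined on a slightly wider region. Below, a function which is locally a minimum of finitely many smooth supersolutions of \eqref{eq} is also called a supersolution.

\begin{Lemma}\label{barrier}
Let $|J|=w>\pi$, $\tau=\tau(w)$ and $g=(z-\gamma_J(x))/\tau$. For all small $\eps>0$ there is a continuous supersolution $b$ on
\[
\mathcal R=\Big\{(x,z):\ \dist(x,J)\le\frac1{4(1+e^{\eps z})}\Big\}
\]
such that $b\ge ce^{-z}-C$ on $\mathcal R$, $b\ge g$ on $J\times\R$, and $b-g\to0$ as $z\to+\infty$, locally uniformly in $J$.
\end{Lemma}

\begin{proof}
Centre $J$ at $0$, and use the coordinates
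\[
\xi=x/\kappa,\qquad \rho=(y+\tau z)/\kappa^2,\qquad \sigma=(z-\tau y)/\kappa^2 .
\]
The graph of $g$ becomes $\sigma=-\log\cos\xi$. A graph $\sigma=U(\xi,\rho)$ is a translator if and only if $Q=0$, where
\[
Q=(1+U_\rho^2)U_{\xi\xi}-2U_\xi U_\rho U_{\xi\rho}+(1+U_\xi^2)U_{\rho\rho}-(1-\tau U_\rho)(1+|DU|^2).
\]
Let $\eps\le\min\{\tau/2,\kappa^{-2}\}$, and define
\[
\mu=1-\frac1{2(1+e^{\eps\rho})},\qquad
U=-\log\cos(\mu\xi)-\frac2{\eps\tau}e^{-\eps\rho}\qquad\text{for }\mu|\xi|<\frac\pi2.
\]
Put $T=\tan(\mu\xi)$, $p=\frac2\tau e^{-\eps\rho}$ and $P=U_\rho=\mu'\xi T+p\ge p$. A direct computation gives
\begin{align*}
Q={}&\mu^2-1-P^2+(1+T^2)(\mu^2p^2+\mu'^2\xi^2)+\tau P^3\\
&+(1+\mu^2T^2)(\mu''\xi T+p'+\tau P)-2\mu\mu'T^2P .
\end{align*}
By Cauchy--Schwarz, $(1+T^2)(\mu^2p^2+\mu'^2\xi^2)\ge\mu^2P^2$. Since $\mu''\ge-\eps\mu'$, we have $\mu''\xi T+p'\ge-\eps P$. Also $0<4\mu'\le\eps/2\le\mu\tau$. So the second line is at least $\tau P/2$, and
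\[
Q\ge(1+P^2)\Big(\frac{\tau p}2-(1-\mu^2)\Big)>0,
\]
because $1-\mu^2\le2(1-\mu)<e^{-\eps\rho}$.

For fixed $(x,z)$ with $|\xi|\le2$, the function $\sigma-U$ decreases strictly in $y$ from $+\infty$ to $-\infty$. Its zero defines a smooth function $y=b_0(x,z)$, with $\{\sigma>U\}=\{y<b_0\}$. Thus $Q>0$ says that $b_0$ is a supersolution. Clearly $b_0\ge g$, and $b_0-g\to0$ as required.

We claim that $b_0>0$ on $\mathcal R$ for large $z$. At $y=0$ we have $\rho\le z/2$, so $1-\mu\ge\frac14e^{-\eps z/2}$. On $\mathcal R$ this gives $\mu|\xi|\le\frac\pi2-ce^{-\eps z/2}$. Hence $U\le\eps z/2+C<\sigma$, which proves the claim. Also $b_0\to+\infty$ uniformly as $z\to-\infty$, since $\sigma-U\to+\infty$ for each fixed $y$.

Choose $K>\max b_0(\cdot,0)$, and then $z_1<0$ with $b_0(\cdot,z_1)>K+1$. The function $b_1=K+e^{z_1-z}$ is a supersolution, and $b_1\ge g$ for $z\le0$. Let $b$ equal $b_0$ for $z\ge0$, $\min\{b_0,b_1\}$ for $z_1\le z\le0$, and $b_1$ for $z\le z_1$.
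\end{proof}

\begin{proof}[Proof of Theorem \ref{trombone}]
\emph{Step 1: global barriers.} Let $G_j=g_j+c_j$. For odd $j$, Lemma \ref{barrier} gives a supersolution $b_j\ge G_j$ on a neighbourhood $\mathcal R_j$ of $\bar J_j\times\R$. For even $j$, its mirror image gives a subsolution $b_j\le G_j$.

Let $j$ be odd and $k=j\pm1\in\{1,\dots,m\}$. On the edge of $\mathcal R_j$ which lies in $J_k\times\R$ we have $\gamma_{J_k}(x)\le C\eps z_++C$. For small $\eps$ this gives $G_k\le C(1+z_-)$ there, so $b_j-G_k$ is bounded below on that edge. Replace $b_j$ by $b_j(x,z-s)+s/\tau(w_j)$, and move $\mathcal R_j$ accordingly. This is a translation along the rulings of $G_j$, so $b_j\ge G_j$ and $b_j-G_j\to0$ still hold. For large $s$ we have $b_j>0$ on $\mathcal R_j$, and $b_j>G_k$ on the edge. We arrange the opposite inequalities for even $j$.

On $(a_0,a_m)\times\R$ set
\[
\overline u=\min\{b_j,G_k:\ j\text{ odd},\ k\text{ even}\},\qquad
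\underline u=\max\{G_j,b_k:\ j\text{ odd},\ k\text{ even}\},
\]
using at each point the functions defined there. For even $k$ we have $G_k\to+\infty$ at $\partial J_k$. Together with the inequalities on the edges, this makes $\overline u$ a continuous supersolution. Likewise $\underline u$ is a continuous subsolution. We have $\underline u\le\overline u$, and both satisfy \eqref{shifts}.

\smallskip
\emph{Step 2: the edges of the strip.} At $x=a_0$ we have $\underline u\to-\infty$, while $\overline u$ is finite. Given $z_0$ and an integer $l\ge1$, consider
\[
B=-l+K(z-z_0)^2+\frac1{K'}\log\big(1+\Lambda(x-a_0)\big)
\]
on $(a_0,a_0+\eta]\times[z_0-1,z_0+1]$. Choose $K$ so that $B>\overline u$ on the horizontal sides. Since $B_{xx}=-K'B_x^2$, we can next choose $K'$ large and $\eta\le1/l$ small so that $B$ is a supersolution for all large $\Lambda$, and so that $\underline u<-l$ on the rectangle. Finally choose $\Lambda$ so that $B>\overline u$ on the right side.

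Near $(a_0,z_0)$ we have $B<1-l$. For each $l$, cover $\{a_0\}\times[-l,l]$ by finitely many such neighbourhoods, and replace $\overline u$ by its minimum with all the corresponding functions $B$. This family is locally finite in the open strip. So $\overline u$ is still a supersolution above $\underline u$, and now $\overline u\to-\infty$ at $x=a_0$. We treat $x=a_m$ in the same way, raising $\underline u$ instead if $m$ is even.

\smallskip
\emph{Step 3: conclusion.} Equation \eqref{eq} is the minimal surface equation for Killing graphs in the metric $e^z\langle\cdot,\cdot\rangle$. It has interior gradient estimates, and its Dirichlet problem with continuous data is solvable on small disks \cite{DLR16}. So Perron's method gives a solution $u$ with $\underline u\le u\le\overline u$. Its graph is complete and satisfies \eqref{shifts}.

Any complete solution on the strip belongs to $\CC$ and has limit planes of multiplicity one, by Theorem \ref{graphs}. If it satisfies \eqref{shifts}, then $u\to(-1)^{j-1}\infty$ on $J_j$ as $z\to+\infty$, so these planes are exactly the planes $\{x=a_j\}$. Hence its entropy is $m+1$ and its gaps are the $w_j$. It is unique by Proposition \ref{compare}. The last assertion of the theorem follows from Proposition \ref{isgraph} and Lemma \ref{exp}.
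\end{proof}

\section{Classification of the pitchforks}\label{sec:pitchforks}

We now take $m=2$ and allow gaps equal to $\pi$. By Section \ref{sec:graph}, a surface $\Sigma\in\CC$ of entropy $3$ has gaps $a,b\ge\pi$ and is a graph over $(0,a+b)\times\R$. In $\{y>0\}$ it has a reaper wing over $(0,a)$ and a planar wing at $x=a+b$. In $\{y<0\}$ it has a planar wing at $x=0$ and a reaper wing over $(a,a+b)$. By Theorem \ref{known}(d), it has a point where $N=\ee_2$.

\begin{Proposition}\label{exist}
For all $a,b\ge\pi$ there is $\Sigma\in\CC$ with entropy $3$ and gaps $a,b$.
\end{Proposition}

\begin{proof}
Let $u_i$ be given by Theorem \ref{trombone}, with gaps $a+1/i$ and $b+1/i$. Let $\tau_1,\tau_2$ be the corresponding values of $\tau$. The translate $u_i(x,z+h)$ has constants $c_1+h/\tau_1$ and $c_2-h/\tau_2$. So Proposition \ref{compare} gives
\begin{equation}\label{slope}
-1/\tau_2\le\partial_zu_i\le1/\tau_1.
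\end{equation}

Translate each graph so that it passes through the origin with normal $\ee_2$. By Lemma \ref{curv} a subsequence converges smoothly. Let $\Sigma$ be the component of the limit through the origin. It lies in a slab of width $a+b$ and has entropy at most $3$. By the strong maximum principle $N_2>0$, so $\Sigma$ is a complete graph $y=u(x,z)$ and belongs to $\CC$. Since $N(0)=\ee_2$, it is neither a plane nor a vertical graph. By Theorem \ref{known}(e), its entropy is $3$.

Let $a'$ and $b'$ be the widths of its reaper wings in $\{y>0\}$ and $\{y<0\}$. On their curves of minima we have $u_z=1/f_W'$ and $u_z=-1/f_W'$ respectively, where $f'_W>0$. The limit of \eqref{slope} gives $\tau(a')\ge\tau(a)$ and $\tau(b')\ge\tau(b)$. Since $a'+b'\le a+b$, we conclude that $a'=a$ and $b'=b$. A reflection puts the gaps in the required order.
\end{proof}

\begin{Proposition}\label{unique}
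Two surfaces $\Sigma,\tilde\Sigma\in\CC$ of entropy $3$ with the same gaps $a,b$, normalized as above, differ by a translation.
\end{Proposition}

\begin{proof}
Both $u$ and $\tilde u$ have critical points. So for some $\delta$ and $h$ the function
\[
g(x,z)=u(x,z)-\tilde u(x-\delta,z-h)
\]
has a critical point. If $g$ is constant, we are done. Otherwise the critical point persists when $\delta$ is perturbed. Exchanging the surfaces if necessary, we may assume that $0<\delta<a+b$ and $\delta\ne a,b$. By adding a constant to $\tilde u$ we may also assume that the critical value is $0$. Let $\Sigma'=\tilde\Sigma+(\delta,0,h)$. By (R2), $\Sigma\cap\Sigma'$ contains four proper rays which meet only at their common origin.

The asymptotic planes of $\Sigma$ are distinct from those of $\Sigma'$. So, by Proposition \ref{asym}, a divergent sequence in $\Sigma\cap\Sigma'\cap\{z\ge-|y|/2\}$ stays at bounded distance from the curves of minima of the four reaper wings. Along it $|y|\to\infty$, and $z\to+\infty$ by Proposition \ref{isgraph}. Hence each ray eventually lies either in $\{z>-|y|/2\}$, with $|y|\to\infty$, or in $\{z<-|y|/2\}$.

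For large $t$ we count the points of $\Sigma\cap\Sigma'$ in $\{|y|=t,\ z>-t/2\}$. By Proposition \ref{asym} and Lemma \ref{cross}, only the following pairs of wings can meet there, and each pair meets at most once:
\begin{itemize}
\item the two reaper wings in $\{y>0\}$, if $\delta<a$;
\item the reaper wing of $\Sigma$ and the planar wing of $\Sigma'$ in $\{y<0\}$, if $\delta>a$;
\item the two reaper wings in $\{y<0\}$, if $\delta<b$;
\item the planar wing of $\Sigma$ and the reaper wing of $\Sigma'$ in $\{y>0\}$, if $\delta>b$.
\end{itemize}
There are thus at most two points, and so $z\to-\infty$ along at least two of the rays.

The projections of these two rays bound a region $D$ in the domain of $g$. The coordinate $z$ is bounded above on $D$, and $g=0$ on $\partial D$. Let $Y$ be the field \eqref{flux} for $\Sigma$ and $\Sigma'$. The divergence theorem for $(\arctan g)\,Y$ gives
\[
\int_{D\cap\{z>-Z\}}\frac{\langle Dg,Y\rangle}{1+g^2}\le Ce^{-Z}.
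\]
Letting $Z\to\infty$, we find that $g$ is constant on $D$. By analyticity it is constant everywhere, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{exist} and \ref{unique} give existence and uniqueness of $P_{a,b}$, and Proposition \ref{isgraph} shows that it is a graph over the whole strip.

If $P_{a,b}$ contains a vertical line, then by Schwarz reflection it is invariant under the half-turn about that line. This reverses the order of the gaps, so $a=b$. Conversely, the pitchfork of width $2a$ belongs to $\CC$, has entropy $3$ and contains a vertical line. Its gaps therefore both equal $a$, and it is $P_{a,a}$.

Finally, let $\Sigma\in\CC$ have $\lambda(\Sigma)<4$, and suppose that it is neither a plane nor a bowl. By Theorem \ref{slab} it lies in a slab and has integer entropy. If $\lambda(\Sigma)<3$, it is a grim reaper or a $\Delta$-wing by Theorem \ref{known}(e). If $\lambda(\Sigma)=3$, its gaps $a,b$ are at least $\pi$ by Lemma \ref{zigzag}, and it is congruent to $P_{a,b}$.
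\end{proof}

\end{document}
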